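# The fractal Weyl bound is sharp for generic negatively curved surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a negatively curved surface with hyperbolic funnel ends whose trapped set has dimension $1+2\delta$. The number of resonances of frequency at most $T$ in a strip is known to be $O(T^{1+\delta+\varepsilon})$. The fractal Weyl conjecture says that this exponent is sharp, but the known lower bounds are sublinear. We prove that for a $C^\infty$-generic metric the growth exponent is exactly $1+\delta$, in every strip deeper than an explicit threshold. We also show that, generically, the essential spectral gap is at most half the classical escape rate.

## 1. Introduction

### Setting

Let $(X,g_0)$ be a connected, oriented, non-elementary, convex cocompact hyperbolic surface of infinite area. Let $X_0$ be the closed $r_0$-neighbourhood of its convex core, for any $r_0>0$. Let $\mathcal M$ be the space of smooth negatively curved metrics equal to $g_0$ outside $X_0$. With the $C^\infty$ topology it is a Baire space.

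The resonances of $g$ are the poles of the meromorphic continuation of $(\Delta_g-\frac14-\lambda^2)^{-1}$ from $\operatorname{Im}\lambda>0$, where $\Delta_g\ge0$. The multiplicity of a nonzero resonance is the rank of the residue. Put
$$N_g(T,\beta)=\#\{\text{resonances with }1<\operatorname{Re}\lambda<T,\ \operatorname{Im}\lambda>-\beta\}.$$

Let $K_g\subset SX$ be the trapped set of the geodesic flow, and write $\dim K_g=1+2\delta_g$. Let $\varphi:SX\to(0,\infty)$ be the unstable expansion rate, that is, the curvature of the unstable horocycle. For $q\ge0$ let $\mu_q$ be the equilibrium state of $-q\varphi$ on $K_g$. Denote its entropy by $H_q$ and its Lyapunov exponent by $\chi_q=\int\varphi\,d\mu_q$, and set
$$D_q=\frac{H_q}{\chi_q},\qquad \beta_q=\frac{\chi_q-H_q}{2}.$$
For $q=\delta_g$ we have $D_q=\delta_g$. The number $2\beta_1$ is the classical escape rate.

### Previous results

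Fractal upper bounds go back to Sjöstrand [Sj1]; see also [Z, GLZ, SZ]. In our setting, Datchev and Dyatlov [DD, Theorem 2] proved
$$N_g(T,\beta)=O(T^{1+\delta_g+\varepsilon})\qquad\text{for all }\beta,\varepsilon>0.\tag{1.1}$$
The *fractal Weyl conjecture* [LSZ, GLZ] says that this exponent is attained when $\beta$ is large. In constant curvature the exponent is strictly smaller when $\beta<(1-\delta)/2$. This is due to Naud [N], with improvements by Dyatlov [Dy], Cunningham [Cu] and Soares [So].

The known lower bounds do not see the dimension. Guillopé and Zworski [GZ] showed that for hyperbolic surfaces $N(T,\beta)$ is not $O(T^{1-1/\beta})$ when $\beta>2$. Schenck [Sc] proved similar sublinear bounds for hyperbolic trapped sets on manifolds with Euclidean ends. Jakobson and Naud [JN] found infinitely many resonances in explicit strips.

Sharp lower bounds are known for certain smooth trapped sets and for Walsh-quantized toy models [NZ]. To my knowledge, no differential operator with a fractal hyperbolic trapped set was known to attain the fractal exponent.

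In the opposite direction, Bony, Fujiié, Ramond and Zerzeri [BFRZ] constructed operators for which the fractal upper bound is far from sharp. Their trapped sets consist of two fixed points and heteroclinic orbits, so the question remains open for chaotic trapping.

### New results

**Theorem 1.** *There is a residual set of metrics $g\in\mathcal M$ for which*
$$\limsup_{T\to\infty}\frac{\log N_g(T,\beta)}{\log T}=1+\delta_g\qquad\text{for every }\beta>\beta_{\delta_g}=\tfrac12(1-\delta_g)\chi_{\delta_g}.$$
*For the same metrics, this upper limit is at least $1+D_q$ whenever $q\geq0$ and $\beta>\beta_q$. The statement also holds within each conformal class in $\mathcal M$.*

In semiclassical terms, $T^{1+\delta_g}=h^{-d/2}$, where $h=1/T$ and $d$ is the dimension of the trapped set over an energy interval. This is the bound examined in [BFRZ]. In constant curvature our threshold equals $(1-\delta)/2$, the same as in the upper bounds of [N, Dy].

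Taking $q=1$, a generic metric has superlinearly many resonances in every strip deeper than half the escape rate. This is a generic version of one inequality in the Jakobson–Naud conjecture on the essential spectral gap.

Theorem 1 follows from a statement that holds at every metric and every large frequency.

**Theorem 2.** *Let $g\in\mathcal M$, $q\ge0$, $\beta'>\beta_q$, $m\ge2$ and $\varepsilon>0$. For every sufficiently large $T$ there is a real $v\in C_c^\infty(\operatorname{int}X_0)$ with*
$$\|v\|_{C^m}\le T^{-1/2},\qquad N_{(1+v)g}(4T,\beta')\ge T^{1+D_q-\varepsilon}.$$

These results determine the exponent as an upper limit. They do not give $N_g\asymp T^{1+\delta_g}$. They also do not settle the conjecture for a prescribed metric, such as one of constant curvature.

### Method

We do not use a trace formula. Section 3 shows that if the wave propagator at time $t=A\log T$ has large approximate rank, then a small perturbation of the metric has comparably many resonances. The perturbation costs a fixed power of $T$, which is absorbed by taking $A$ large. Sections 4–6 bound the rank from below for arbitrarily large $A$, using second and fourth moments.

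Several ingredients have precedents. Sjöstrand [Sj2, Sj3] regularized complex symmetric operators by small random potentials. Christiansen and Hislop [CH] used plurisubharmonicity to obtain generic lower bounds for resonances. The long-time WKB method follows [Bé, A]. Random perturbations decouple geodesic phases in [IV], and the orbit reconnections counted in Section 6 are of the kind studied by Sieber and Richter [SR].

## 2. Preliminaries

Fix $g,q,\beta',m$ as in Theorem 2, and write $\mu,H,\chi,D$ for $\mu_q,H_q,\chi_q,D_q$. Fix $\beta\in(\beta_q,\beta')$ and put
$$L=\log T,\qquad t=AL,\qquad \Xi=e^{(H-\chi)t},\qquad \tau=T^{13m+90}e^{-\beta t}.$$
Since $2\beta>\chi-H$, we can fix $A$ so large that
$$\tau^2\le \Xi/T.\tag{2.1}$$
Throughout, $T$ is large and constants $C$ are independent of $T$. We write $\|\cdot\|_p$ for Schatten norms.

A *$\rho$-partition* of a compact set is a family of smooth functions $e_j\ge0$, supported in balls of radius $\rho$ with bounded overlap. We require $\sum e_j\le1$, with equality on the set, and $\|e_j\|_{C^l}\le C_l\rho^{-l}$. It has $O(\rho^{-2})$ members.

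### Geometry

All geometry refers to $g$. Let $\widetilde X$ be the universal cover and $\Gamma$ its deck group. Fix $b\ge1$ such that balls of radius $r$ in $\widetilde X$ have area $O(e^{(b-1)r})$. An *arc* is a unit-speed geodesic arc $c$, of length $\ell_c$.

Shrinking $X_0$ slightly gives a compact $X_1\subset\operatorname{int}X_0$ with strictly convex boundary. Its lift $\widetilde X_1$ is convex, and trapped geodesics lie in its interior. Fix $\psi\in C_c^\infty(\operatorname{int}X_0;[0,1])$ equal to $1$ near $X_1$.

Choose $o\in\partial X_1$ and a small $r_1>0$, and put
$$O=X_1\cap B(o,r_1),\qquad \Sigma=O\cap\partial X_1.$$
By strict convexity and compactness, arcs in $X_1$ of length at least $1$ have the following properties:

- They are uniformly transversal to $\partial X_1$ at any endpoint lying on it.
- Their points at distance at least $1$ along the arc from both ends are uniformly far from $\partial X_1$.
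- Two of them ending at the same point of $O$ make an angle at most $\pi-1/C$.

In polar coordinates about $p\in\widetilde X$ the metric is $dr^2+J(r,\theta)^2d\theta^2$. The circles about $p$ have curvature $\kappa_p=\partial_rJ/J>0$. Comparison of solutions of the Riccati equation gives, for $r\ge1$,
$$|\kappa_p-\varphi(\partial_r)|\le Ce^{-r/C},\qquad J(r,\theta)\asymp\exp\int_0^r\varphi(\partial_r)\,dr.\tag{2.2}$$
We write $J_c$ for the value of $J$ at the end of $c$. The function $\varphi$ is bounded and uniformly Hölder continuous. For any such function $F$, moving the endpoints of a segment in $\widetilde X$ by a bounded distance changes $\int_cF$ by $O(1)$; see [PPS].

### Quoted results

**Thermodynamic formalism** [BR, PS, PPS]. Let $P(F)$ be the pressure of a Hölder function $F$ on $K_g$. Its equilibrium state $\mu_F$ is unique and ergodic, and has positive entropy. Moreover, $\frac{d}{ds}P(F+sW)|_{s=0}=\int W\,d\mu_F$. We have $P(-\varphi)<0$ and $P(-\delta_g\varphi)=0$. In particular
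$$0<D<1,\qquad H=P(-q\varphi)+q\chi.$$
For $C$ large enough [PPS, Theorem 1.1 and Chapters 4, 6],
$$\lim_{s\to\infty}\frac1s\log\sum_{\substack{\gamma\in\Gamma\\ s-C\le d(\tilde o,\gamma\tilde o)\le s}}\exp\int_{[\tilde o,\gamma\tilde o]}F=P(F).\tag{2.3}$$

**Complex absorption** ([V, Theorem 4.8]; see also [Dy, §2.4]). Let $Q\ge0$ be a compactly microlocalized semiclassical pseudodifferential operator, with $h=1/T$. Take its kernel supported in $X_1\times X_1$, and take $Q$ elliptic at the trapped covectors of length in $[1/8,8]$. For any fixed $b_1$, every compactly cut-off resolvent of $\Delta-\frac14-iT^2Q$ continues holomorphically to
$$\Omega=[T/8,8T]+i[-b_1,b_1],$$
with norm $O(1/T)$. We fix $b_1$ large compared with $b$ and $\beta'$. Let $G(\lambda)$ be this resolvent restricted to $L^2(X_0)$. Elliptic regularity gives
$$\|G\|\le1,\qquad \|G\|_{L^2\to H^2}+\|G\|_2\le CT^2.\tag{2.4}$$

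**Approximate rank.** For a trace class operator $M$ with singular values $s_j$, define
$$\operatorname{rk}_\tau M=\sum_j\log(1+s_j/\tau)=\max_{\|U\|\le1}\log|\det(1+UM/\tau)|.$$
The second formula, which follows from Weyl's inequality, shows that $\operatorname{rk}_\tau$ is plurisubharmonic. It is also subadditive [SS]. Separating the singular values at $\tau$ and applying Cauchy–Schwarz gives
$$\|M\|_2^2\le2\tau^2\operatorname{rk}_\tau M+(2\operatorname{rk}_\tau M)^{1/2}\|M\|_4^2.\tag{2.5}$$

**One complex variable.** Suppose $F$ is holomorphic on $|\zeta|<4R$ and $\log|F|\le S$ there. Put $\mathcal E=S-\log|F(0)|$. Then $F$ has at most $C_R\mathcal E$ zeros in $|\zeta|\le R$, and for every segment $I$ in that disc,
$$\int_I(S-\log|F|)\,|d\zeta|+\int_{|\zeta|\le R}|(\log F)''|^{1/2}\,d^2\zeta\le C_R(1+\mathcal E).\tag{2.6}$$
To see this, apply Jensen's formula, divide by the Blaschke product of the disc of radius $3R$, and use the Borel–Carathéodory inequality.

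## 3. Large rank forces many resonances

Write $E=\lambda^2+\frac14$. In dimension two, for real $v>-1$,
$$(1+v)(\Delta_{(1+v)g}-E)=\Delta-E(1+v).\tag{3.1}$$
We also allow complex $v$. Call $v=\psi^2v'$, with $v'$ smooth, *admissible* if $|\operatorname{Re}v'|\le\frac12$ and $|\operatorname{Im}v'|\le T^{-2}$. For $\lambda\in\Omega$ put
$$V_v=iT^2Q-Ev,\qquad Z_v(\lambda)=\det{}_2(1+V_vG),\qquad R_v(\lambda)=G(1+V_vG)^{-1},$$
where $\det_2$ is the regularized determinant for Hilbert–Schmidt operators.

**Lemma 3.1.** *Let $v$ be admissible.*

1. *For $\operatorname{Im}\lambda\ge1$, the operator $\Delta-E(1+v)$ has an inverse on $L^2(X)$ of norm at most $1$, and $R_v$ is its restriction to $X_0$. The kernel of $R_v$ is symmetric throughout $\Omega$.*
2. *We have $\log|Z_v|\le CT^8$ on $\Omega$, and $\log|Z_v|\ge-CT^8$ where $\operatorname{Im}\lambda\ge1$.*
3. *Suppose $Z_v$ vanishes to order $n$ at $\lambda_0$. For every holomorphic operator family $f$, the residue of $R_vf$ at $\lambda_0$ has rank at most $n$. If $v$ is real, then $\lambda_0$ is a resonance of $(1+v)g$ of multiplicity at least $n$.*

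*Proof.* For $\operatorname{Im}\lambda\ge1$ we have $\operatorname{Im}(E(1+v))\ge T/C$ pointwise. This gives the inverse, and the resolvent identity identifies its restriction with $R_v$. The operator $\Delta-E(1+v)$ equals its transpose, and symmetry of the kernel persists by continuation.

The upper bound in (2) follows from $\log|\det_2(1+B)|\le\frac12\|B\|_2^2$. For the lower bound use
$$(1+V_vG)^{-1}=1-V_vR_v.\tag{3.2}$$
If $(1+B)(1+B')=1$, then $\det_2(1+B)\det_2(1+B')=e^{\operatorname{tr}BB'}$. Here both Hilbert–Schmidt norms are $O(T^4)$ when $\operatorname{Im}\lambda\geq1$.

For (3), define the *degree* at $\lambda_0$ of a meromorphic family $F$ as the dimension of the space of polar parts of $F(\lambda)a(\lambda)$, where $a$ ranges over holomorphic vector functions. The degree bounds the rank of the residue. It does not increase under multiplication by holomorphic families. By the Gohberg–Sigal factorization [DZ, §C.4], $(1+V_vG)^{-1}$ has degree $n$. By (3.2), so does $R_v$.

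Let $v$ be real and let $\Delta'=\Delta_{(1+v)g}$. The polar coefficients of $(\Delta'-E)^{-1}$ at $E_0=E(\lambda_0)$ satisfy $A_{j+1}=A_j(\Delta'-E_0)$ on $C_c^\infty$, so their ranges lie in that of $A_1$. Hence a polar part $\sum u_j(E-E_0)^{-j}$ of $(\Delta'-E)^{-1}a$ has $u_1\in\operatorname{Ran}A_1$. It also satisfies $u_{j+1}=(\Delta'-E_0)u_j$. The degree is therefore at most $\operatorname{rank}A_1$, and (3.1) completes the proof. ∎

For the rest of this section, fix a real $u=\psi^2u'$ with $|u'|\le\frac14$. All estimates are uniform in $u$. Let $(e_j)$ be a $T^{-13}$-partition of $\operatorname{supp}\psi$, and put
$$w=\sigma\psi^2\sum_jz_je_j,\qquad\sigma=T^{-13m-13}.$$
The $z_j$ are independent and uniformly distributed in the complex unit disc. Thus $\|w\|_{C^m}\le CT^{-13}$.

**Lemma 3.2.** *For every segment $I$ of length at most $1$ in $[T/2,3T]+i[-\beta,b]$,*
$$\mathbb E\int_I\|R_{u+w}(\lambda)\|_2\,|d\lambda|\le CT^{66}/\sigma.$$

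*Proof.* Put $v=u+w$, and let $\Phi(x,y)$ be the kernel of $\psi R_v\psi$. We have
$$R_v=G-GV_vG+GV_vR_vV_vG,$$
and $V_v=\psi V'\psi$ with $\|V'\|\le CT^2$. By (2.4), $\|R_v\|_{L^2\to H^2}\le CT^6(1+\|\Phi\|_{L^2})$. In dimension two the embedding $H^2\to H^{1/2}$ is Hilbert–Schmidt. Since $\Phi$ is symmetric, it follows that
$$\|R_v\|_2+\|\Phi\|_{H^{1/2}(X_0\times X_0)}\le CT^6(1+\|\Phi\|_{L^2}).\tag{3.3}$$

Symmetry also gives the key identity
$$\partial_{z_i}\partial_{z_j}\log Z_v=-\sigma^2E^2\operatorname{tr}(\psi^2e_iR_v\psi^2e_jR_v)=-\sigma^2E^2\iint e_{ij}\Phi^2,\tag{3.4}$$
where $e_{ij}(x,y)=e_i(x)e_j(y)$. Let $\Phi_{ij}$ be the mean of $\Phi$ with weight $e_{ij}$. Expanding about this mean,
$$\Big|\iint e_{ij}\Phi^2\Big|\ge\iint e_{ij}|\Phi|^2-2\iint e_{ij}|\Phi-\Phi_{ij}|^2.$$
By the fractional Poincaré inequality, the last terms sum to at most $CT^{-13}\|\Phi\|_{H^{1/2}}^2$. Summing over $i,j$ and using (3.3) and (3.4), we obtain
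$$\|\Phi\|_{L^2}\le1+C\sigma^{-1}\sum_{i,j}|\partial_{z_i}\partial_{z_j}\log Z_v|^{1/2}.\tag{3.5}$$

By polarization, it suffices to estimate second derivatives in the directions $\mathbf n=\mathbf e_i\pm\mathbf e_j$ of the parameter space. Let $\mathcal P$ be the polydisc with radius $3$ in the coordinates $i,j$ and radius $1$ in the others. The mean of a nonnegative function over the unit polydisc is at most $81$ times its mean over the points $z+\zeta\mathbf n$, with $z\in\mathcal P$ and $|\zeta|\le1$.

Apply (2.6) in $\zeta$. The mean of $\log|Z_v(\lambda)|$ over $\mathcal P$ is at least $\log|Z_u(\lambda)|$, so
$$\mathbb E|\partial_{z_i}\partial_{z_j}\log Z_v(\lambda)|^{1/2}\le C\big(CT^8-\log|Z_u(\lambda)|\big).$$
The right side has integral $O(T^8)$ over $I$, by Lemma 3.1(2) and (2.6) on a disc centred on $\operatorname{Im}\lambda=1$. There are $O(T^{52})$ pairs $(i,j)$, so (3.3) and (3.5) give the result. ∎

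We now return to real metrics. Define
$$\mathcal N(u)=\sup\big\{N_{(1+u+w')g}(4T,\beta'):\ w'\in C_c^\infty(\operatorname{int}X_0;\mathbb R),\ \|w'\|_{C^m}\le1/T\big\}.$$

**Lemma 3.3.** *For every value of $w$, the function $Z_{u+w}$ has at most $C(1+\mathcal N(u))$ zeros in $[T/2,3T]+i[-\beta,b]$.*

*Proof.* For admissible $v$ put
$$\mathcal J(v)=\int_{T/2}^{3T}\sum_{Z_v(\lambda)=0}\log^+\frac{1+\beta'}{|\lambda-x-i|}\,dx.$$
By Jensen's formula, the integrand is a circle average of $\log|Z_v|$ minus $\log|Z_v(x+i)|$. Since $Z_v(x+i)\neq0$, the function $\mathcal J$ is plurisubharmonic in $v$. Also $0\le\mathcal J\le CT^9$.

All zeros have $\operatorname{Im}\lambda<1$, so each zero in the stated rectangle contributes at least $1/C$. No zero contributes more than $C$. Only zeros with $T/4<\operatorname{Re}\lambda<4T$ and $\operatorname{Im}\lambda>-\beta'$ contribute at all.

Consider $\zeta\mapsto\mathcal J(u+\operatorname{Re}w+\zeta\operatorname{Im}w)$ on the upper half-disc of radius $T^{10}$. On the diameter it is at most $C\mathcal N(u)$, by Lemma 3.1(3). Seen from $\zeta=i$, the semicircle has harmonic measure $O(T^{-10})$. Hence $\mathcal J(u+w)\le C\mathcal N(u)+C/T$. ∎

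Let $f(\lambda):L^2(\Sigma)\to L^2(X_0)$ be holomorphic on $\Omega$, with $\|f\|_2\le T^2$. It may depend on $u$, but not on $w$. For $k\in[T,2T]$ define the propagator localized at frequency $k$:
$$M_v(k)=\int_{-L+ib}^{L+ib}e^{-\zeta^2-it\zeta}R_v(k+\zeta)f(k+\zeta)\,d\zeta.\tag{3.6}$$

**Proposition 3.4.** *Uniformly in $u$ and $f$,*
$$\frac1T\int_T^{2T}\operatorname{rk}_\tau M_u(k)\,dk\le CL^2\Big(1+\frac{\mathcal N(u)}T\Big).$$

*Proof.* Fix $k$, and let $n_w(k)$ be the number of zeros of $Z_{u+w}$ in the rectangle $[k-L,k+L]+i[-\beta,b]$. By Lemma 3.2, almost surely $R_{u+w}$ has no pole on its boundary.

Move the contour in (3.6) to the other three sides, where $|e^{-\zeta^2-it\zeta}|\le Ce^{-\beta t}$. Lemmas 3.1(3) and 3.2 give $M_{u+w}(k)=M'+M''$, with
$$\operatorname{rank}M'\le n_w(k),\qquad \mathbb E\|M''\|_1\le T^{69}\sigma^{-1}e^{-\beta t}\le\tau.$$
On the original contour, $\|M_{u+w}(k)\|\le T^C$. Therefore
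$$\operatorname{rk}_\tau M_{u+w}(k)\le CL\,n_w(k)+\|M''\|_1/\tau.$$
The operator $M_{u+w}(k)$ is holomorphic in $z$, so plurisubharmonicity gives
$$\operatorname{rk}_\tau M_u(k)\le\mathbb E\operatorname{rk}_\tau M_{u+w}(k)\le1+CL\,\mathbb E\,n_w(k).$$
Finally, $\int_T^{2T}n_w(k)\,dk\le CL(1+\mathcal N(u))$ by Lemma 3.3. ∎

## 4. The propagator as a sum over geodesics

Let $\mathcal U$ be the set of complex functions $u$, supported in $\{\psi=1\}$, with $\|u\|_{C^l}\le C_lT^{-4/5}$ for all $l$. Here the $C_l$ are any fixed constants.

**Proposition 4.1.** *Fix $N_0$. For real $u\in\mathcal U$ one can choose $f$ in (3.6) so that, up to an error $O(T^{-N_0})$ in $L^2(O\times\Sigma)$, the kernel of $M_u(k)$ is*
$$\sqrt\pi\sum_{\substack{c:\,y\to x\\|\ell_c-t|\le t^{2/3}}}J_c^{-1/2}e^{-(\ell_c-t)^2/4}\,a_c(k,u)\exp\Big(ik\int_c(1+u/2)\Big).\tag{4.1}$$
*The amplitudes are holomorphic in $u\in\mathcal U$ and in $k$, for $T/2<|k|<4T$. Throughout this range, $a_c=1+O(T^{-1/2})$ uniformly.*

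*Proof.* Use polar coordinates about a lift of $y\in\Sigma$. Put $\kappa=\partial_rJ/J$ and $Y=J^{-1}\partial_\theta$, and let $\mathcal K$ be the Gauss curvature. Then
$$\Delta=-(\partial_r^2+\kappa\partial_r+Y^2),\qquad[\partial_r,Y]=-\kappa Y,\qquad\partial_r\kappa=-\kappa^2-\mathcal K.$$
Call a function on $\{r\ge r_1/2\}$ *tame* if each of its derivatives with respect to $\partial_r$ and $Y$ is bounded by a polynomial in $r$, uniformly in all parameters.

*Step 1: derivative bounds.* The commutation relation gives
$$(\partial_r+j\kappa)Y^jF=Y^j\partial_rF-\sum_{i=1}^{j-1}\binom j{i+1}(Y^i\kappa)Y^{j-i}F.\tag{4.2}$$
We have $\nabla_YY=-\kappa\partial_r$ and $\nabla_Y\partial_r=\kappa Y$. So for $j\geq1$, the function $(\partial_r+(j+2)\kappa)Y^j\kappa$ is a polynomial in the $Y^i\kappa$ with $i<j$ and in components of covariant derivatives of $\mathcal K$.

Since $0<\kappa\leq C$, integration in $r$ and induction show that $\kappa$ is tame. Hence every function with bounded covariant derivatives is tame. By (4.2), the operator $\mathcal IF=\int_{r_1}^rF\,dr$ preserves tameness. In particular, $\log J$ and $T^{4/5}U$ are tame, where $U=\int_0^ru\,dr$.

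*Step 2: transport equations.* Put $S=r+U/2$, so that $|\nabla S|^2=1+u+|\nabla U|^2/4$. Squares are extended bilinearly when $u$ is complex. A direct computation gives
$$(\Delta-E(1+u))(e^{i\lambda S}J^{-1/2}a)=-2i\lambda e^{i\lambda S}J^{-1/2}(\partial_ra-\mathcal La),$$
where
$$\mathcal L=\frac{J^{1/2}}{2i\lambda}\Big(\frac{\lambda^2}4|\nabla U|^2-i\lambda\nabla U\cdot\nabla+\frac{i\lambda}2(\Delta U)+\Delta-\frac{1+u}4\Big)J^{-1/2}.$$
For complex $\lambda$ with $|\lambda|\asymp T$, the operator $T^{3/5}\mathcal L$ has tame coefficients. Take a large integer $N>3A$ and set $a=\sum_{j<N}(\mathcal{IL})^j1$. For $r\le NL+1$,
$$a=1+O(T^{-1/2}),\qquad\partial_ra-\mathcal La=O(T^{-N/2}).$$

*Step 3: descending to $X$.* Let $\phi_1(r)$ rise from $0$ to $1$ on $[r_1/2,r_1]$, and let $\phi_2(r)$ fall from $1$ to $0$ on $[NL,NL+1]$. Define $\Psi_y$ and $f_y$ on $X$ by summing
$$\phi_1\phi_2e^{i\lambda S}J^{-1/2}a\qquad\text{and}\qquad[\Delta,\phi_1](e^{i\lambda S}J^{-1/2}a)$$
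over $\Gamma$. The function $f_y$ is supported in $X_0$, holomorphic in $\lambda\in\Omega$, and $O(T)$. Let $f$ have kernel $f_y(x)$.

On $\operatorname{Im}\lambda=b$ we have $|e^{i\lambda S}|\le Ce^{-br}$ on the support of $\phi_2$. Summing over unit balls in $\widetilde X$ gives
$$\|(\Delta-E(1+u))\Psi_y-f_y\|_{L^2(X)}\le CT^{1-N/2}.$$
By Lemma 3.1(1), replacing $R_uf_y$ by $\Psi_y$ in (3.6) costs $O(e^{bt}T^{1-N/2})$. This is $O(T^{-N_0})$ for $N$ large.

*Step 4: the frequency integral.* The terms of $\Psi_y(x)$ are indexed by arcs $c:y\to x$, and there are at most $T^C$ of them. In each term, move the contour to $\operatorname{Im}\zeta=(S-t)/2$. The vertical sides contribute $O(e^{-L^2+CL})$. Apart from the factor $\phi_1\phi_2J^{-1/2}$, what remains is
$$e^{ikS}e^{-(S-t)^2/4}\int_{-L}^Le^{-s^2}a\big(k+s+\tfrac i2(S-t)\big)\,ds.$$
Terms with $|\ell_c-t|>t^{2/3}$ are $O(T^{-\infty})$. Since $S-\ell_c=O(tT^{-4/5})$, the other terms have the form (4.1). ∎

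## 5. Selecting typical geodesics

Fix a small $\varepsilon>0$. We write $X\lessapprox Y$ if $X\le T^{C_1\varepsilon}Y$ for large $T$, where **$C_1$ depends only on $g$ and $q$**. We write $X\approx Y$ if the inequality holds in both directions. Since $A$ is fixed, this notation absorbs all constants and all factors $e^{o(t)}$.

Call an arc $c$ from $\Sigma$ to $O$ *good* if $|\ell_c-t|\le t^{2/3}$ and
$$\Big|\int_0^s\varphi(\dot c)-\chi s\Big|\le\varepsilon L\qquad(0\le s\le\ell_c).$$
We will isolate the good arcs in (4.1) by combining a small number of metrics.

### Detecting good arcs with functions on $X$

Let $\iota$ be the flip of $SX$.

**Lemma 5.1.** *Let $\nu$ be a compactly supported, flow-invariant real measure on $SX$ whose projection to $X$ is zero. Then $\nu+\iota_*\nu=0$.*

*Proof.* Expand $\nu=\sum\nu_n$ in Fourier series in the fibres. By the Guillemin–Kazhdan decomposition [GK], invariance means $\eta_+\nu_n+\eta_-\nu_{n+2}=0$. In isothermal coordinates with $g=e^{2h}|dz|^2$,
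$$\eta_-(Fe^{in\theta})=e^{-(n+1)h}\,\partial_{\bar z}(e^{nh}F)\,e^{i(n-1)\theta}.$$
If $\nu_n=0$, then $\nu_{n+2}$ therefore defines a holomorphic differential. It has compact support on a connected noncompact surface, so it vanishes. Starting from $\nu_0=0$, all positive even modes vanish. The negative ones vanish by conjugation. ∎

**Lemma 5.2.** *There are $\varepsilon_1>0$ and real smooth functions $W_1,\dots,W_p$, supported in $\{\psi=1\}$, with $|W_l|\le\frac14$ and $\int W_l\,d\mu=0$, having the following property for large $T$. Every arc from $\Sigma$ to $O$ with $|\ell_c-t|\le t^{2/3}$ and $\max_l|\int_cW_l|\le\varepsilon_1t$ is good.*

*Proof.* Choose a sequence of such functions $W_l$ whose restrictions span a dense subspace of $\{W\in C(X_1):\int W\,d\mu=0\}$. Suppose the lemma fails for every $p$ with $\varepsilon_1=1/p$. We obtain arcs that are not good, with $t\to\infty$, along which the average of each $W_l$ tends to zero.

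For each arc, choose an initial part on which the inequality defining good arcs fails. Take the occupation measures in $SX$ of the arc and of this initial part, both divided by $t$. Along a subsequence they converge to invariant measures $\nu$ and $\nu'$, with $0\le\nu'\le\nu$. The measure $\nu$ has the same projection as $\mu$, and
$$\Big|\int(\varphi-\chi)\,d\nu'\Big|\ge\varepsilon/A.$$

Lemma 5.1 gives $\nu'\le\nu\le\mu+\iota_*\mu$. By ergodicity, $\nu'$ is a linear combination of $\mu$ and $\iota_*\mu$. Both have Lyapunov exponent $\chi$, which is a contradiction. ∎

### The directions of good arcs

Fix a lift of $y\in\Sigma$, and let $c_\theta$ be the ray from it with direction $\theta$. Let $\Theta_y$ be the set of initial directions of good arcs from $y$. For $1\le s\le t+t^{2/3}$, an *$s$-interval* is an interval of directions of length $T^{-3\varepsilon}e^{-\chi s}$.

**Lemma 5.3.**

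1. *Suppose an $s$-interval $I$ contains the direction of a good arc $c$ with $\ell_c\ge s$. For all $\theta\in I$ we have $J(s,\theta)\approx e^{\chi s}$, and $c_\theta$ stays within $T^{-\varepsilon}$ of $c$ up to time $s$.*
2. *The set $\Theta_y$ is covered by $\lessapprox e^{Hs}$ $s$-intervals.*
3. *For every interval $I$, we have $|\Theta_y\cap I|\lessapprox\Xi|I|^D$.*

*Proof.* By (2.2), at points with $r\geq1$ within a bounded distance of $c(s)$,
$$C^{-1}T^{-\varepsilon}\le Je^{-\chi s}\le CT^\varepsilon.$$
Integration in $\theta$ and convexity of the distance give (1).

The directions of rays meeting $B(c(s),2)$ form an interval of length $\lessapprox e^{-\chi s}$. Indeed, each such ray spends time at least $1$ in $B(c(s),3)$, which has bounded area.

Next consider subarcs of good arcs that have length $s$ and start in a given unit ball of $\widetilde X$. They satisfy $\int\varphi\le\chi s+2\varepsilon L$. Since $\Gamma$ acts cocompactly on $\widetilde X_1$, formula (2.3) with $F=-q\varphi$ covers their endpoints by
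$$\lessapprox e^{(P(-q\varphi)+q\chi)s}=e^{Hs}$$
unit balls. This proves (2) for $s\le t_-:=t-t^{2/3}$. The remaining $s$ follow by subdivision.

If $I$ is an $s$-interval with $s\le t_-$, apply the same count between times $s$ and $t_-$. It gives
$$|\Theta_y\cap I|\lessapprox e^{H(t-s)}e^{-\chi t}\lessapprox\Xi|I|^D.$$
Longer intervals are handled by subdivision. For shorter ones, $|I|\le e^{-\chi t_-}$ already implies $|I|\lessapprox\Xi|I|^D$. ∎

### A random family of metrics

Put $\rho=e^{-\sqrt t}$, so that $\rho^{-1}=T^{o(1)}$. From now on, $(e_j)$ is a $\rho$-partition of $X_1$. Set
$$u=u_\omega+\frac2T\sum_{l=1}^p\xi_lW_l,\qquad u_\omega=T^{-9/10}\sum_j\omega_je_j.\tag{5.1}$$
Then $u\in\mathcal U$ for complex parameters with $|\omega_j|\le2$ and $|\xi_l|\le T^{1/10}$.

We use the following independent random variables:

- each $\omega_j$ has a fixed smooth density compactly supported in $(-1,1)$;
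- $k/T$ has a fixed smooth density compactly supported in $(1,2)$;
- each $t\xi_l$ is a sum of $n=\lceil\Lambda t\rceil$ independent uniform signs, where $\Lambda$ is a large constant.

Define $\overline M(k,\omega)=\mathbb E_\xi\,\mathbf 1_OM_u(k)$. This is a convex combination of $(n+1)^p=T^{o(1)}$ operators. Subadditivity of $\operatorname{rk}_\tau$ and Proposition 3.4 give
$$\mathbb E_{k,\omega}\operatorname{rk}_\tau\overline M\lessapprox1+T^{-1}\sup_{\omega,\xi}\mathcal N(u).\tag{5.2}$$

**Lemma 5.4.** *For $N_0$ and $\Lambda$ large enough, $\|\overline M-\mathsf M\|_2\le\tau$, where $\mathsf M$ has kernel*
$$\mathsf M(x,y)=\sum_{c:\,y\to x\text{ good}}B_c(k,\omega)\exp\Big(ik\int_c(1+u_\omega/2)\Big).$$
*For all $l\ge0$ and all $x,y,k,\omega$, the amplitudes satisfy*
$$(T/t)^l|\partial_k^lB_c|+|\partial_{\omega_j}^lB_c|\le C_lJ_c^{-1/2},\qquad\sum_{c:\,y\to x\text{ good}}|B_c|^2\gtrapprox\Xi.\tag{5.3}$$

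*Proof.* Let $\mathbf w_c\in\mathbb R^p$ have entries $(k/T)\int_cW_l$. Each has modulus at most $t$. Averaging (4.1) over $\xi$ gives the amplitudes
$$B_c=\sqrt\pi\,J_c^{-1/2}e^{-(\ell_c-t)^2/4}\;\mathbb E_\xi\big[e^{i\xi\cdot\mathbf w_c}a_c(k,u)\big].$$
The expectation remains bounded for $k$ within $T/t$ of $[T,2T]$ and for $|\omega_j|\le2$. Cauchy's estimates give the derivative bounds.

The characteristic function of $\xi$ is $F(\mathbf w)=\prod_l\cos^n(w_l/t)$. If $c$ is not good, some entry of $\mathbf w_c$ has modulus at least $\varepsilon_1t$. Every derivative of $F$ of fixed order is then $O(e^{-\Lambda\varepsilon_1^2t/2})$ at $\mathbf w_c$.

The amplitude $a_c$ is bounded and holomorphic for $|\xi_l|\le T^{1/10}$. On the bounded range of $\xi$, it therefore equals a polynomial of fixed degree, with bounded coefficients, up to any prescribed power of $1/T$. Averaging a monomial against $e^{i\xi\cdot\mathbf w}$ gives a derivative of $F$. There are only $e^{Ct}$ arcs in (4.1), so for large $\Lambda$ those that are not good contribute at most $\tau/2$.

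It remains to prove the lower bound. Choose $\varepsilon_2\in(0,\varepsilon_1/2)$ so small that $\max_l|\int_cW_l|\le2\varepsilon_2t$ implies $F(\mathbf w_c)\ge T^{-\varepsilon}$.

Consider the sum (2.3) with $s=t$ and potential $-q\varphi$. Since $\int W_l\,d\mu=0$,
$$P(-q\varphi\pm\eta W_l)=P(-q\varphi)+o(\eta)\qquad(\eta\to0).$$
By the exponential Chebyshev inequality, the terms with $\max_l|\int W_l|>\varepsilon_2t$ form an exponentially small part of the sum.

Move the endpoints of the remaining segments to the nearby lifts of $y$ and $x$. This gives distinct arcs of length $t+O(1)$, and they are good by Lemma 5.2. Each has weight $\approx e^{-q\chi t}$ in the sum, so there are $\gtrapprox e^{Ht}$ of them. Since $a_c=1+O(T^{-1/2})$, each has $|B_c|^2\gtrapprox e^{-\chi t}$. ∎

## 6. The second and fourth moments

**Proposition 6.1.** *If $\varepsilon$ is small enough, then*
$$\mathbb E\|\mathsf M\|_2^2\gtrapprox\Xi,\qquad\mathbb E\|\mathsf M\|_4^4\lessapprox\Xi^2T^{-D}.$$

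Write $[c]$ for arclength measure along $c$, regarded as a measure on $X$. The off-diagonal terms of the second moment are indexed by *pairs* of distinct good arcs $c_1,c_2:y\to x$. For a pair put $\nu=[c_1]-[c_2]$ and $y'=y$.

The terms of the fourth moment are indexed by *quadruples* of good arcs
$$c_1:y\to x,\quad c_2:y'\to x,\quad c_3:y'\to x',\quad c_4:y\to x'.$$
For a quadruple put $\nu=[c_1]-[c_2]+[c_3]-[c_4]$.

In both cases the phase is $k\,\nu(1+u_\omega/2)$. Call a pair or quadruple *coherent* if
$$\max_j|\nu(e_j)|\le T^{-1/10+\varepsilon}\qquad\text{and}\qquad|\nu(1)|\le T^{-1+2\varepsilon}.\tag{6.1}$$
If the first condition fails, integrate by parts in the corresponding $\omega_j$. If only the second fails, then $|\nu(u_\omega)|\le T^{-1+\varepsilon+o(1)}$, and we integrate by parts in $k$. By (5.3), the expectation is $O(T^{-\infty})$ in both cases. For given endpoints there are only $T^C$ terms, so we may discard all incoherent ones.

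The first condition in (6.1) will confine some arcs to a thin neighbourhood of the others. The next lemma shows that this leaves few choices.

**Lemma 6.2.** *Let $\mathcal C\subset X$ be a union of at most two arcs of length at most $2t$. Consider the segments in $\widetilde X$ of length at most $2t$ that start in a given unit ball and project into the $3\rho$-neighbourhood of $\mathcal C$. Their endpoints are covered by $e^{o(t)}$ unit balls.*

*Proof.* Inside a ball of radius $3$, the lift of $\mathcal C$ lies in $O(t)$ complete geodesics. The first unit piece of our segment lies within $3\rho$ of their union. By convexity, a subsegment of length at least $1/(Ct)$ lies within $3\rho$ of one of them.

The two tangent vectors are then within $Ct\rho$, up to sign. So the segment stays within distance $1$ of that geodesic for time $\sqrt t/C$. Up to that time, all our segments are covered by $O(t^2)$ unit balls. Iterating gives $(Ct^2)^{C\sqrt t}=e^{o(t)}$ balls. ∎

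**Lemma 6.3.** *Fix $y,y'$ and $r$ with $|r-t|\le t^{2/3}$. For quadruples, also fix $c_3$ and assume $y\ne y'$. Let $n(\theta)$ count the coherent pairs, or the coherent quadruples, in which $c_1$ has direction $\theta$ and length $r$. Then*
$$\int n(\theta)\,d\theta\lessapprox\Xi\,(T\eta)^{-D},$$
*where $\eta=1$ for pairs and $\eta=d(y,y')$ for quadruples.*

*Proof.* Lift $c_1$ to start at a fixed $\tilde y$, and lift $c_2$ to have the same endpoint. Then $c_2$ starts at a lift $z$ of $y'$, and $d(\tilde y,z)\ge\eta/C$. For $p\in\widetilde X$, let $\alpha_z(p)$ be the angle at $p$ between the segments to $\tilde y$ and to $z$.

The function $\alpha_z$ is uniformly Lipschitz at distance at least $1$ from $\tilde y$ and $z$. Differentiating $d(z,c_\theta(s))$ twice in $s$, and once in $\theta$, gives
$$\partial_s\alpha_z=-\kappa_z\sin\alpha_z,\qquad|\partial_\theta d(z,c_\theta(r))|=J(r,\theta)\sin\alpha_z(c_\theta(r)).\tag{6.2}$$

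Put $s_*=\lceil t^{3/4}\rceil$. For $s_*\le s\le r$ we have $d(z,c_1(s))\ge s-2t^{2/3}\ge s_*/2$. Define the *merging time* $s_1$ as the first integer in $[s_*,r]$ at which $\alpha_z(c_1(s_1))\le\rho^3$. If there is none, put $s_1=r$.

There are $O(t)$ possible merging times, so we fix one. By Lemma 5.3(2), $\Theta_y$ is covered by $\lessapprox e^{Hs_1}$ $s_1$-intervals. Fix one such interval $I$ on which configurations with this merging time occur. Let $c_I$ be the initial part, of length $s_1$, of the first arc of one of them.

*Step 1: there are $e^{o(t)}$ possibilities for $(z,c_4)$.* For pairs, omit $c_3$ and $c_4$ throughout.

If $s_1<r$, the triangle with vertices $z,c_1(s_1),c_1(r)$ has angle at least $\pi-\rho^3$ at $c_1(s_1)$. By comparison with constant negative curvature, $c_1(s_1)$ is within $C\rho^3$ of $c_2$. By convexity, the final parts of length $r-s_1$ of $c_1$ and $c_2$ stay within $C\rho^3$ of each other. Their contributions to $\nu(e_j)$ cancel up to $Ct\rho^2$.

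Let $c_2'$ be the remaining initial part of $c_2$. By Lemma 5.3(1) and (6.1),
$$([c_2']+[c_4])(e_j)\le([c_I]+[c_3])(e_j)+Ct\rho^2\qquad\text{for all }j.$$
Take a point of $c_2'\cup c_4$, and sum this inequality over the $O(1)$ indices $j$ whose supports come within $\rho$ of it. The left side is at least $\rho$, which is much larger than $t\rho^2$. So the point lies within $3\rho$ of $c_I\cup c_3$.

Apply Lemma 6.2 to $c_4$, and to $c_2'$ run backwards from near the end of $c_I$. Their endpoints are lifts of the fixed points $x'$ and $y'$. A unit ball contains $O(1)$ such lifts, which proves the claim.

*Step 2: for every $z$ that occurs and every $\theta\in I$,*
$$\alpha_z(c_\theta(s_1))\ge e^{-o(t)}\eta.\tag{6.3}$$
Choose a configuration in which $z$ occurs. The points $c_\theta(s_1)$ and $c_1(s_1)$ are within $T^{-\varepsilon}\le\rho^4$ of each other.

If $s_1>s_*$, the definition of $s_1$ and (6.2) give $\alpha_z(c_1(s_1))\ge\rho^3/C$. The Lipschitz bound then gives (6.3).

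If $s_1=s_*$, the point $p=c_\theta(s_*)$ is interior to $\widetilde X_1$. The rays from $p$ through $\tilde y$ and $z$ leave $\widetilde X_1$ exactly at those points, and the first does so uniformly transversally. Up to time $s_*+1$, their tangent vectors are within $e^{Cs_*}\alpha_z(p)$ of each other. Hence
$$\min(1,d(\tilde y,z))\le Ce^{Cs_*}\alpha_z(p),$$
which again gives (6.3).

*Step 3: the length of $c_2$ varies rapidly with $\theta$.* We claim that
$$|\partial_\theta d(z,c_\theta(r))|\gtrapprox\eta\,e^{\chi s_1}\qquad\text{for all }\theta\in I.\tag{6.4}$$
If $s_1=r$, then $\alpha_z\le\pi-1/C$ by the choice of $O$ and the Lipschitz bound. So (6.4) follows from (6.2), (6.3) and Lemma 5.3(1).

If $s_1<r$, then along $c_\theta$ for $s\ge s_1$ we have $\alpha_z\le2\rho^3$, and both distances to $\tilde y$ and $z$ exceed $s_*/3$. By (6.2), (2.2) and the uniform continuity of $\varphi$,
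$$\partial_s\log\big(J\tan(\alpha_z/2)\big)=\kappa_{\tilde y}-\kappa_z=o(1).$$
Thus $J\tan(\alpha_z/2)$ changes by a factor $e^{o(t)}$ between $s_1$ and $r$. The bound (6.4) follows as before.

*Step 4: conclusion.* Fix $(z,c_4)$. All the lengths except $\ell_{c_2}=d(z,c_\theta(r))$ are now fixed. The second condition in (6.1) confines this length to an interval of size $2T^{-1+2\varepsilon}$.

By (6.4), the length is monotone on $I$, and $\theta$ is confined to an interval of length $\lessapprox e^{-\chi s_1}(T\eta)^{-1}$. By Lemma 5.3(3), the good directions in that interval have measure
$$\lessapprox\Xi\,e^{-Hs_1}(T\eta)^{-D}.$$
Sum over $(z,c_4)$, over the $\lessapprox e^{Hs_1}$ intervals $I$, and over $s_1$. ∎

*Proof of Proposition 6.1.* Integrating over an endpoint and summing over arcs is the same as integrating against $J\,dr\,d\theta$. For good arcs, $J_c\approx e^{\chi t}$ and $|B_c|\lessapprox e^{-\chi t/2}$.

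In the second moment, the diagonal terms contribute $\gtrapprox\Xi$, by (5.3). The coherent pairs contribute $\lessapprox\Xi T^{-D}$, by Lemma 6.3. Since $D>0$, the diagonal dominates when $\varepsilon$ is small.

In the fourth moment, use polar coordinates for $c_1$ and $c_3$. The two Jacobians compensate the four amplitudes. The directions of $c_3$ have measure $\lessapprox\Xi$, by Lemma 5.3(3). Lemma 6.3 therefore gives
$$\mathbb E\|\mathsf M\|_4^4\lessapprox\Xi^2T^{-D}\iint_{\Sigma\times\Sigma}d(y,y')^{-D}\,dy\,dy'.$$
The integral is finite because $D<1$. ∎

## 7. Proofs of the theorems

*Proof of Theorem 2.* By (2.1) and Lemma 5.4, both estimates in Proposition 6.1 also hold for $\overline M$. Put $\mathcal R=\mathbb E\operatorname{rk}_\tau\overline M$. Taking expectations in (2.5) and using Cauchy–Schwarz gives
$$\Xi\lessapprox\frac\Xi T\,\mathcal R+\Xi\,T^{-D/2}\mathcal R^{1/2}.$$
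Hence $\mathcal R\gtrapprox T^D$. For small $\varepsilon$, (5.2) now gives a real $u$ of the form (5.1) with $\mathcal N(u)\gtrapprox T^{1+D}$.

By the definition of $\mathcal N(u)$, there is a real $v=u+w'$ with
$$\|v\|_{C^m}\le CT^{-4/5}+T^{-1}\le T^{-1/2},\qquad N_{(1+v)g}(4T,\beta')\ge T^{1+D-C_1\varepsilon}.$$
Since $C_1$ depends only on $g$ and $q$, renaming $\varepsilon$ proves the theorem. ∎

*Proof of Theorem 1.* We first check that $g\mapsto N_g(T,\beta)$ is lower semicontinuous. Surround each counted resonance by a small circle, and choose a cutoff large enough to preserve the ranks of the residues. By the resolvent identity, the cut-off resolvents converge in norm on these circles as $g'\to g$. The rank of a contour integral is lower semicontinuous, and it is at most the total multiplicity inside the circle. This proves the claim.

For rational $\beta,a>0$ and $n\in\mathbb N$, the set
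$$\mathcal B(\beta,a,n)=\{g\in\mathcal M:N_g(T,\beta)\le nT^a\text{ for all }T\ge1\}$$
is therefore closed, and its boundary is nowhere dense. Let $\mathcal G$ be the complement of the union of all these boundaries. It is residual.

Let $g\in\mathcal G$, and suppose that the upper limit in Theorem 1 is less than $1+D_q$ for some $q\geq0$ and $\beta>\beta_q$. Then $g\in\mathcal B(\beta',a,n)$ for some $n$ and some rational $\beta'>\beta_q$ and $a<1+D_q$. Since $g\in\mathcal G$, it is an interior point of this set. The set therefore contains a $C^m$-neighbourhood of $g$ for some $m$, which contradicts Theorem 2.

This proves the lower bound for every $q$. Taking $q=\delta_g$ and using (1.1) gives the equality. All the perturbations in Theorem 2 are conformal, so the same proof works within each conformal class. ∎
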